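\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fj}{\widetilde{\mathcal{F}}_{J,L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Exact optimality of stripes for all integrable power laws}
\author{Claude}
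\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the model of Goldman and Runa, in which $J$ times the $1$-perimeter competes with a radial repulsive kernel decaying like $|\zeta|^{-p}$. For every dimension $d\ge2$ and every $p>d$ we prove that, when $J$ is close to its critical value (which is infinite if $p\le d+1$), the minimizers are exactly periodic stripes. This holds in every box commensurate with the optimal period and in every sufficiently large box, with a threshold for $J$ independent of the box. Earlier results on power laws required $p\ge d+2-\varepsilon$. In commensurate boxes we obtain the same conclusion for the Euclidean perimeter, which includes the dipolar case $d=2$, $p=3$. The proof rests on a calibration for Yukawa kernels, valid in all dimensions, and on a stability estimate which allows one to perturb the kernel.
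\end{abstract}

\section{Introduction}

We study the model for stripe formation introduced by Goldman and Runa \cite{GR}. Given $d\ge2$ and $J,L>0$, the energy of a $[0,L)^d$-periodic set $E$ with outer normal $\nu^E$ is
\begin{equation}\label{functional}
\Fj(E):=\frac1{L^d}\left(J\int_{\partial E\cap[0,L)^d}|\nu^E|_1\,d\HH^{d-1}-\int_{[0,L)^d\times\R^d}K(x-y)|\chi_E(x)-\chi_E(y)|\,dx\,dy\right),
\end{equation}
where $|\nu|_1:=\sum_i|\nu_i|$. In \cite{GR} the kernel is $K(\zeta)=(1+|\zeta|^p)^{-1}$. The non-local term of a non-trivial set is then finite precisely when $p>d$, and this is our only assumption on $p$. More generally, we allow any radial $K\in L^1(\R^d)$ which is non-negative, smooth outside a ball, and satisfies
\begin{equation}\label{hypK}
\lim_{|\zeta|\to\infty}|\zeta|^{p+|\alpha|}\,\partial^\alpha\big(K(\zeta)-|\zeta|^{-p}\big)=0\qquad\text{for every multi-index }\alpha.
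\end{equation}
Other examples are $\max(1,|\zeta|)^{-p}$ and, for $d=2$ and $p=3$, the kernel $2|\zeta|^{-1}-2(1+|\zeta|^2)^{-1/2}$ of a magnetic film. The critical coupling $J_c:=\int_{\R^d}K(\zeta)|\zeta_1|\,d\zeta$ is finite if and only if $p>d+1$. As $J\uparrow J_c$, minimizers are expected to be \emph{stripes of width $h$} for some large $h$. By this we mean the set
\[
E_h:=\bigcup_{j\in\Z}\,[2jh,(2j+1)h)\times\R^{d-1},
\]
up to translations and permutations of the coordinates. For $p>2d$, it is shown in \cite{GR} by $\Gamma$-convergence that rescaled minimizers converge to stripes. Our main theorem gives exact stripes for all $p>d$.

\begin{theorem}\label{main}
Let $d\ge2$ and $p>d$. There are $J_0\in(0,J_c)$ and $\Lambda>0$, depending only on $d$ and $K$, such that for every $J\in(J_0,J_c)$ the energy per unit volume of $E_h$ attains its minimum $e_J$ at a unique width $h_J$, and the following holds.
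\begin{itemize}
\item[i)] If $L\in2h_J\N$, the minimizers of $\Fj$ are exactly the stripes of width $h_J$.
\item[ii)] If $L\ge\Lambda h_J$, every minimizer consists of stripes of width $L/(2N)$, where $N=\lfloor L/(2h_J)\rfloor$ or $N=\lceil L/(2h_J)\rceil$.
\item[iii)] If $p\ge d+2$, then for every $L>0$ every minimizer other than $\emptyset$ and $\R^d$ consists of stripes of width $L/(2N)$ for some $N\in\N$.
\end{itemize}
\end{theorem}

Part i) does not depend on the anisotropy. Let $\Fj^{\rm iso}$ be the functional \eqref{functional} with the Euclidean perimeter, that is, with $|\nu^E|_1$ replaced by $1$.

\begin{theorem}\label{iso}
Let $d\ge2$, $p>d$ and $J\in(J_0,J_c)$. For every $L>0$ and every $[0,L)^d$-periodic set $E$ we have $\Fj^{\rm iso}(E)\ge e_J$, with equality if and only if $E$ is the image of $E_{h_J}$ under a rigid motion. In particular, if $L=2h_J|z|$ for some $z\in\Z^d\setminus\{0\}$, all minimizers are of this form.
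\end{theorem}

To compare directly with \cite{GR}, let $K=(1+|\zeta|^p)^{-1}$, $\beta:=p-d-1>0$ and $\tau:=J_c-J$. Measuring lengths in units of $\tau^{-1/\beta}$ and energies in units of $\tau^{(p-d)/\beta}$ turns \eqref{functional} into a functional $\F_{\tau,L}$. Its expression \eqref{Ftau} also makes sense for $\tau=0$.

\begin{corollary}\label{gamma}
For every $p>d+1$ and $L>0$, the functionals $\F_{\tau,L}$ are equicoercive in $L^1$ for small $\tau$ and $\Gamma$-converge to $\F_{0,L}$ as $\tau\to0$. The limit is finite only on one-dimensional sets if and only if $p\ge d+2$. For every $p>d+1$ there are $\tau_0,L_0,C>0$ such that, for $0<\tau<\tau_0$ and $L\ge L_0$, the minimizers of $\F_{\tau,L}$ are stripes of width $h$ with $|h-h^\star_\tau|\le C/L$. Here $h_\tau^\star:=\tau^{1/\beta}h_J$ has a finite positive limit as $\tau\to0$.
\end{corollary}

Several results have been obtained since \cite{GR}. For the $1$-perimeter and the kernel $(1+|\zeta|_1)^{-p}$, Daneri and Runa proved exact optimality of stripes when $p\ge d+2$, first in fixed or commensurate boxes \cite{DR1} and then uniformly in all boxes \cite{DR2}. Kerschbaum \cite{Ker} reached $p\ge d+2-\varepsilon$ for a small $\varepsilon>0$. For the Euclidean perimeter and radial kernels, Daneri and Runa \cite{DR3} treated $p\ge d+3$, with a threshold for $\tau$ depending on $L$. These works use the fact that corners or curvature become very expensive as $J\uparrow J_c$, which fails for smaller $p$. Very recently, Reggiani \cite{Reg} proved by a linear programming bound that, for $2\le d\le7$, stripes minimize the Yukawa and Ohta--Kawasaki energies in commensurate boxes. The case $d\ge8$ is left open there. His inequality can be integrated over positive superpositions of Yukawa kernels. Such superpositions are unbounded at the origin, so the kernel of \cite{GR} is not among them.

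The proofs go as follows. We compare a set with the stripes having the same Euclidean perimeter per unit volume. For Yukawa kernels, this comparison holds in every dimension (Proposition \ref{yukawa}). For $d\le7$ this is Reggiani's inequality; our proof is different and uses a calibration built from the gradient of the potential. At large scales, $K$ is a positive superposition of Yukawa kernels up to a small error. The error has no sign and has infinite range, so we need to bound its effect \emph{linearly} by the Yukawa deficit, uniformly in $L$. This is the content of Proposition \ref{stability}, the central step of the paper. It starts from two ingredients of \cite{Reg}: the identity \eqref{certificate}, and the lifting of one-dimensional kernels to radial ones, which are then paired with the defect in the $BV$ translation inequality. We take divided differences of \eqref{certificate} in the screening parameter, which restores positivity in all dimensions, and then interpolate at double nodes as in the theory of Beurling--Selberg functions \cite{Va}. Theorem \ref{iso} follows. For incommensurate boxes we show that the anisotropy nearly quantizes the perimeter (Proposition \ref{quantization}). Here we combine the splitting of \cite{GR}, an argument in the spirit of Friedgut, Kalai and Naor \cite{FKN}, and a winding number.

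Some cases are not covered. For $p<d+2$, we do not identify the minimizers in incommensurate boxes with $L<\Lambda h_J$. For the Euclidean perimeter, Theorem \ref{iso} gives only a lower bound in incommensurate boxes, whereas \cite{DR3} allows any fixed box when $p\ge d+3$. Finally, we use that $K$ is radial, so the variant $(1+|\zeta|_1)^{-p}$ is outside our framework.

The functional \eqref{functional} is a continuous version of Ising models with competing interactions, for which stripes are known to be optimal in dimension one \cite{GLL} and, near the critical coupling, for $p>2d$ \cite{GLS,GS}. The case $d=2$, $p=3$ describes films with perpendicular magnetization, whose stripe phase was analyzed by Garel and Doniach \cite{GD}. To our knowledge, Theorem \ref{iso} is the first proof that stripes are optimal among all periodic patterns in that case. For related Coulomb models, see also \cite{Mu,ACO} and the references in \cite{Reg}.

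Section \ref{sec:not} fixes the notation and Section \ref{sec:prel} collects elementary estimates. The Yukawa inequality is proved in Section \ref{sec:yuk}, and the stability and quantization estimates in Section \ref{sec:rig}. Theorems \ref{main} and \ref{iso} are proved in Section \ref{sec:min}, and Corollary \ref{gamma} in Section \ref{sec:gamma}.

\section{Notation}\label{sec:not}

We write $A\les B$ if $A\le CB$ with $C$ depending only on $d$ and $K$, and $A\sim B$ if $A\les B\les A$. We set $\N:=\{1,2,\dots\}$, $\beta:=p-d-1$, $Q_L:=[0,L)^d$ and $\zeta_i^\perp:=\zeta-\zeta_ie_i$. The open ball of radius $r$ centered at the origin is $B_r$. Sets are identified up to null sets, and \emph{periodic} means $Q_L$-periodic for some $L$. For a periodic function, $\fint f$ is its mean and $\|f\|^2:=\fint|f|^2$. For $R\in L^1(\R^d)$ we let $\widehat R(\xi):=\int R(\zeta)e^{-i\xi\cdot\zeta}d\zeta$. If $R$ is radial, we regard $\widehat R$ as a function of $k=|\xi|$.

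\subsection{Sets of finite perimeter}

We refer to \cite{AFP} for the standard facts used below. Sets of infinite perimeter have energy $+\infty$, and all sets considered from now on have locally finite perimeter. With $\partial E$ the reduced boundary, let
\[
P(E):=\frac{\HH^{d-1}(\partial E\cap Q_L)}{L^d},\qquad P^i(E):=\frac1{L^d}\int_{\partial E\cap Q_L}|\nu_i^E|,\qquad P_1(E):=\sum_{i=1}^dP^i(E)\ge P(E).
\]
The function $\sigma_E(\zeta):=\fint|\chi_E(\cdot+\zeta)-\chi_E|$ is continuous and subadditive, and
\begin{equation}\label{translation}
\sigma_E(\zeta)\le\frac1{L^d}\int_{\partial E\cap Q_L}|\nu^E\cdot\zeta|\le\sum_{i=1}^dP^i(E)|\zeta_i|.
\end{equation}
We always write $u:=2\chi_E-1=\sum_{\xi\in\frac{2\pi}L\Z^d}\hat u(\xi)e^{i\xi\cdot x}$. By Parseval's identity,
\begin{equation}\label{parseval}
\sigma_E(\zeta)=\frac12\sum_\xi|\hat u(\xi)|^2\big(1-\cos(\xi\cdot\zeta)\big),
\end{equation}
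and $\mu_E:=\sum_\xi|\hat u(\xi)|^2\delta_{|\xi|}$ is a probability measure on $[0,\infty)$. For stripes, $P(E_h)=1/h$ and
\[
\sigma_{E_h}(\zeta)=\dist(\zeta_1/h,2\Z),\qquad \mu_{E_1}=\sum_{j\ge1}\frac8{k_j^2}\,\delta_{k_j},\qquad k_j:=(2j-1)\pi.
\]

\section{The functional and preliminary results}\label{sec:prel}

For $R\in L^1(\R^d)$ let $\NN_R(E):=\int R\,\sigma_E$, so that $\Fj=JP_1-\NN_K$ and $\Fj^{\rm iso}=JP-\NN_K$. Since $\NN_K$ is bounded and continuous in $L^1$, both functionals have minimizers. With $K^h(\zeta):=h^pK(h\zeta)$ we have
\begin{equation}\label{scaling}
P(hE)=h^{-1}P(E),\qquad \NN_K(hE)=h^{d-p}\NN_{K^h}(E).
\end{equation}
Let $a_d:=\fint_{S^{d-1}}|\theta_1|\,d\theta$ and define
\[
\phi_E(r):=a_dP(E)r-\fint_{S^{d-1}}\sigma_E(r\theta)\,d\theta,\qquad \LL_E(\varphi):=\int\varphi\,d(\mu_E-\mu_{E_1}).
\]
By \eqref{translation}, $\phi_E\ge0$. Since $\phi_E$ is also superadditive, it is non-decreasing. Moreover $\phi_{E_1}=0$ on $[0,1]$. Using \eqref{parseval} as well, we get for radial $R\in L^1(\R^d)$
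\begin{align}
\NN_R(E_1)-\NN_R(E)&=\tfrac12\LL_E(\widehat R),\label{fourierside}\\
\NN_R(E_1)-\NN_R(E)&=\int R(\zeta)\phi_E(|\zeta|)\,d\zeta\qquad\text{if $P(E)=1$ and $R=0$ outside $B_1$.}\label{realside}
\end{align}

We next record how the $1$-perimeter penalizes sets which are not one-dimensional. Let
\[
\Theta_E(\zeta):=\sum_{i=1}^dP^i(E)|\zeta_i|-\sigma_E(\zeta),\qquad X_i(\zeta):=\sum_\xi|\hat u(\xi)|^2\big(1-\cos(\xi_i\zeta_i)\big)\big(1-\cos(\xi\cdot\zeta_i^\perp)\big).
\]
Both are non-negative. Formula \eqref{split} below is a Fourier version of \cite[Lemma 3.2]{GR}.

\begin{lemma}
For every radial non-negative $R\in L^1(\R^d)$, every $i$ and all $l,l'\in\N$,
\begin{gather}
\frac12\int RX_i=\int R(\zeta)\big[\sigma_E(\zeta_ie_i)+\sigma_E(\zeta_i^\perp)-\sigma_E(\zeta)\big]d\zeta\le\int R\,\Theta_E,\label{split}\\
X_i(l'\zeta_ie_i+l\zeta_i^\perp)\le2ll'X_i(\zeta).\label{dilate}
\end{gather}
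If $Q$ is a cube with sides parallel to the axes and $c>0$, then
\begin{equation}\label{cube}
\sum_{|\xi_i|\ge c,\ l|\xi_i^\perp|\ge c}|\hat u(\xi)|^2\le C(c,Q)\,l\int_QX_i.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{parseval}, the bracket in \eqref{split} equals $\frac12X_i(\zeta)$ plus a function which is odd in $\zeta_i$. By \eqref{translation}, it is at most $\Theta_E(\zeta)$. This gives \eqref{split}.

Next, $4X_i(\zeta)=\|w\|^2$ with $w:=u(\cdot+\zeta)-u(\cdot+\zeta_ie_i)-u(\cdot+\zeta_i^\perp)+u$. Since $|w|\in\{0,2,4\}$, we have $2|w|\le w^2\le4|w|$. The double difference associated with $l'\zeta_ie_i+l\zeta_i^\perp$ is a sum of $ll'$ translates of $w$, so the triangle inequality in $L^1$ gives \eqref{dilate}.

Finally, average \eqref{dilate} with $l'=1$ over $Q$. The mean of $(1-\cos(\xi_i\zeta_i))(1-\cos(l\xi\cdot\zeta_i^\perp))$ is the product of the means of the two factors. For the frequencies in \eqref{cube} both are bounded below, because $\sup_{|\xi'|\ge c}|\fint_Qe^{i\xi'\cdot\zeta}d\zeta|<1$.
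\end{proof}

For each $i$, decompose $u=m+u_i+u_i'+r_i$. Here $m:=\fint u$, the function $u_i$ collects the non-zero frequencies with $\xi_i^\perp=0$, the function $u_i'$ the non-zero frequencies with $\xi_i=0$, and $r_i$ the remaining ones. Thus $\bar u_i:=m+u_i$ is the average of $u$ over $x_i^\perp$.

\begin{lemma}\label{fkn}
We have $1-m^2\le\sum_i(\|u_i\|^2+\|r_i\|^2)$ and, for every $i$, $\|u_i\|^2\|u-\bar u_i\|^2\le5\|r_i\|^2$.
\end{lemma}

\begin{proof}
The first inequality is clear from Parseval's identity. Let $U:=u-r_i=\bar u_i+(m+u_i')-m$, so that $|U|\le3$. The functions $u_i$ and $u_i'$ have mean zero and depend on different variables. Hence $\fint U^2u_iu_i'=2\|u_i\|^2\|u_i'\|^2$, while $\fint u^2u_iu_i'=0$ because $u^2=1$. As $|U^2-u^2|\le4|r_i|$, the Cauchy--Schwarz inequality gives $\|u_i\|\|u_i'\|\le2\|r_i\|$. We conclude using $\|u-\bar u_i\|^2=\|u_i'\|^2+\|r_i\|^2$ and $\|u_i\|\le1$.
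\end{proof}

We now approximate $K^h$ by means of the Yukawa kernels
\[
G_\lambda(\zeta):=\int_0^\infty(4\pi t)^{-d/2}e^{-\lambda t-|\zeta|^2/(4t)}\,dt,\qquad \widehat G_\lambda(k)=\frac1{k^2+\lambda},\qquad\lambda>0.
\]
Integrating first in $\lambda$ shows that $|\zeta|^{-p}=c_0\int_0^\infty G_\lambda(\zeta)\lambda^{(p-d)/2}d\lambda$ for some $c_0>0$. Let
\[
Y_A:=c_0\int_0^AG_\lambda\,\lambda^{(p-d)/2}\,d\lambda.
\]
Then $0\le Y_A\le|\zeta|^{-p}$, and $Y_A\in L^1(\R^d)$ because $p>d$. Fix a smooth radial function $0\le\eta\le1$ with $\eta=0$ on $B_{1/4}$ and $\eta=1$ outside $B_{1/2}$. With $M:=2d+6$, define
\[
[R]:=\max_{|\alpha|\le M}\sup_{\zeta}\,(1+|\zeta|)^{p+|\alpha|}|\partial^\alpha R(\zeta)|,\qquad \|\varphi\|_*:=\sup_{k\ge0}|\varphi(k)|+\max_{0\le l\le2}\sup_{k\ge1}k^M|\varphi^{(l)}(k)|.
\]
The second norm applies to Borel functions on $[0,\infty)$ whose restriction to $[1,\infty)$ is $C^2$.

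\begin{lemma}\label{approx}
For smooth radial $R$ we have $\|\widehat R\|_*\les[R]$. Moreover,
\[
\lim_{h,A\to\infty}[\eta(K^h-Y_A)]=0,\qquad\text{and}\qquad\lim_{h\to\infty}\int(Y_A-K^h)_+=0\quad\text{for every }A.
\]
\end{lemma}

\begin{proof}
We have $|\widehat R|\le\|R\|_{L^1}\les[R]$. For $l\le2$, the distribution $\xi_1^M\partial_1^l\widehat R$ is, up to a unimodular constant, the Fourier transform of $\partial_1^M(\zeta_1^lR)$, whose $L^1$ norm is $\les[R]$. This proves the first claim.

By \eqref{hypK}, $[\eta(K^h-|\zeta|^{-p})]\to0$ as $h\to\infty$. For $|\zeta|\ge1/4$, $\lambda\ge1$ and $|\alpha|\le M$, scaling and the exponential decay of $G_1$ give $|\partial^\alpha G_\lambda(\zeta)|\les e^{-\sqrt\lambda|\zeta|/2}$. Hence $[\eta(|\zeta|^{-p}-Y_A)]\to0$ as $A\to\infty$. The last limit follows by dominated convergence, since $0\le K^h\to|\zeta|^{-p}\ge Y_A$ pointwise.
\end{proof}

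We close this section with the energy of stripes. On a stripe $\{|x_1|<h/2\}$ where $u=1$, the periodic solution of $\lambda v-\Delta v=u$ is $v=\lambda^{-1}\big(1-\cosh(\sqrt\lambda x_1)/\cosh(\sqrt\lambda h/2)\big)$. Since $\NN_{G_\lambda}=\frac12(\lambda^{-1}-\fint uv)$, we find
\begin{equation}\label{yukstripes}
\NN_{G_\lambda}(E_h)=\lambda^{-3/2}h^{-1}\tanh(\sqrt\lambda h/2).
\end{equation}
Let $S(t):=\int K(\zeta)\dist(t\zeta_1,2\Z)\,d\zeta$. This function is continuous on $[0,\infty)$, with $S(0)=0$ and $S(1/h)=\NN_K(E_h)$.

\begin{lemma}\label{stripes}
The function $S$ is $C^2$ for small $t>0$. There is $c_1>0$ such that, as $t\downarrow0$,
\[
S''(t)=-(c_1+o(1))\,t^{p-d-2}\qquad\text{and}\qquad S'(t)\to J_c.
\]
\end{lemma}

\begin{proof}
For $R\in L^1(\R^d)$ and $\theta\in(1/2,2)$,
\[
\NN_R(E_{1/\theta})=\theta\int(1-\eta)R\,|\zeta_1|\,d\zeta+\theta^{-d}\int(\eta R)(\zeta/\theta)\dist(\zeta_1,2\Z)\,d\zeta.
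\]
If $[\eta R]<\infty$, this is a $C^2$ function of $\theta$ whose second derivative is bounded by $C[\eta R]$. We apply this to $R=K^h-Y_A$. By \eqref{scaling} and \eqref{yukstripes},
\[
\left|h^{p-d-2}S''(1/h)-\frac{c_0}4\int_0^A\lambda^{\beta/2}\tanh''(\sqrt\lambda/2)\,d\lambda\right|\les[\eta(K^h-Y_A)].
\]
Since $\tanh''$ is negative on $(0,\infty)$ and decays exponentially, Lemma \ref{approx} gives the first limit. In particular $S$ is concave near $0$, so $S'(t)$ and $S(t)/t$ have the same limit. This limit is $J_c$ by Fatou's lemma, because $t^{-1}\dist(t\zeta_1,2\Z)\le|\zeta_1|$ with equality when $t|\zeta_1|\le1$.
\end{proof}

\section{A sharp inequality for Yukawa kernels}\label{sec:yuk}

In this section we show that stripes maximize $\NN_{G_\lambda}$ at fixed perimeter. Let $v\in H^2_{\rm loc}(\R^d)$ be periodic and let $s:=|\nabla v|$. On $\{s>0\}$ we set
\[
\mathbf n:=\nabla v/s,\qquad T:=\Delta v-\mathbf n\cdot D^2v\,\mathbf n.
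\]
On $\{s=0\}$ we have $D^2v=0$ almost everywhere, and all expressions containing $\mathbf n$ or $T$ are understood to vanish. The next lemma is a Bochner-type integration by parts, with the Hessian split along level sets as in \cite{SZ}.

\begin{lemma}\label{bochner}
Let $g\in C^1([0,\infty))$ with $g(0)=0$ and $g'$ bounded and non-negative. Then $V_g:=g(s)\mathbf n$ belongs to $H^1_{\rm loc}$ and, with $g$ and $g'$ evaluated at $s$,
\[
\dive V_g=g'\Delta v+\Big(\frac gs-g'\Big)T,\qquad \fint\Big(g'+\frac gs\Big)T\Delta v\ge\fint g'T^2.
\]
\end{lemma}

\begin{proof}
The map $w\mapsto g(|w|)w/|w|$ is $C^1$ with bounded differential, so the chain rule applies. In an orthonormal basis starting with $\mathbf n$, this differential is ${\rm diag}(g',g/s,\dots,g/s)$, and
\[
D^2v=\begin{pmatrix}\alpha&\omega^{\top}\\ \omega&B\end{pmatrix},\qquad {\rm tr}\,B=T,\qquad\Delta v=\alpha+T.
\]
Hence $\dive V_g=g'\alpha+(g/s)T$, which is the first claim. Two integrations by parts, justified by approximating $v$ in the second factor, give
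\[
\fint\dive V_g\,\Delta v=\fint\sum_{i,j}\partial_i(V_g)_j\,\partial_{ij}v=\fint g'(\alpha^2+|\omega|^2)+\frac gs(|\omega|^2+|B|^2)\ge\fint g'\alpha^2.
\]
It remains to observe that $(g'+g/s)T\Delta v=\dive V_g\,\Delta v-g'\alpha^2+g'T^2$.
\end{proof}

\begin{proposition}\label{yukawa}
Let $\lambda,h>0$. Every periodic set $E$ with $P(E)=1/h$ satisfies $\NN_{G_\lambda}(E)\le\NN_{G_\lambda}(E_h)$.
\end{proposition}

\begin{proof}
By scaling we may take $\lambda=1$. Let $v\in H^2_{\rm loc}$ be the periodic solution of $v-\Delta v=u$, and let $z:=-u\Delta v=1-uv$. Then $\fint z=2\NN_{G_1}(E)$. Since $z-z^2=-v\Delta v$, we also have
\begin{equation}\label{energyid}
\fint(z^2+s^2)=\fint z.
\end{equation}
Set $a:=1/\cosh(h/2)$ and $b:=\tanh(h/2)$, so that $a^2+b^2=1$. By \eqref{yukstripes}, we must prove that $\fint z\le2b/h$. Define
\begin{align*}
W(s)&:=\min\big(\sqrt{a^2+s^2},1\big),& f(s)&:=2\int_0^s(1-W(s'))\,ds',\\
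q(s)&:=\frac{f(s)/s-f'(s)}{W(s)},& g(s)&:=\frac1s\int_0^ss'q(s')\,ds',
\end{align*}
so that $g'+g/s=q$. We claim that
\begin{equation}\label{keyq}
2g'\ge q^2.
\end{equation}
For $0<s\le b$, write $s=a\sinh t$ with $0<t\le h/2$. Then $W=a\cosh t$ and
\[
f=2s-sW-a^2t,\qquad q=1-\frac t{\sinh t\cosh t},\qquad \frac gs=\frac12\Big(1-\frac{t^2}{\sinh^2t}\Big).
\]
Therefore
\[
2g'=1-\frac{2t}{\sinh t\cosh t}+\frac{t^2}{\sinh^2t}\ge q^2.
\]
For $s\ge b$ we have $sq=f(b)$, and hence $g=f(b)-c/s$ for a constant $c$. Thus $s^2q^2$ and $s^2g'$ are constant on $[b,\infty)$, and \eqref{keyq} follows from the continuity of $q$ and $g'$ at $b$.

These formulas show that both $f$ and $g$ satisfy the assumptions of Lemma \ref{bochner}, and that $0\le f\le f(b)=b-a^2h/2$. By that lemma and the relation $\Delta v=-uz$,
\[
-u\dive V_f=f'z-uWqT=f'z+qT\Delta v+uqT(z-W).
\]
For the first term on the right, $W^2\le a^2+s^2$ and \eqref{energyid} give
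\[
\fint f'z=\fint\big(2z-z^2-W^2+(z-W)^2\big)\ge\fint z-a^2+\fint(z-W)^2.
\]
For the second, Lemma \ref{bochner} and \eqref{keyq} give $\fint qT\Delta v\ge\frac12\fint q^2T^2$. On the other hand, $-\fint u\dive V_f\le2f(b)P(E)$, as one sees by mollifying $V_f$ and using $|V_f|\le f(b)$. Altogether,
\begin{equation}\label{calibrated}
2f(b)P(E)\ge\fint z-a^2+\fint\Big((z-W)^2+uqT(z-W)+\frac12q^2T^2\Big)\ge\fint z-a^2.
\end{equation}
When $P(E)=1/h$, the left-hand side equals $2b/h-a^2$.
\end{proof}

\begin{remark}
Inequality \eqref{calibrated} holds for every periodic $E$ and every $h$. It is the periodic Yukawa bound of \cite{Reg}, now without the restriction $d\le7$. The Ohta--Kawasaki bound follows by rescaling and letting $\lambda\to0$.
\end{remark}

\section{Rigidity results}\label{sec:rig}

Throughout this section, $E$ is a $Q_L$-periodic set with $P(E)=1$, and no constant depends on $L$. By Proposition \ref{yukawa} and \eqref{fourierside}, $\LL_E(\widehat G_\lambda)\ge0$ for all $\lambda>0$. We measure the distance of $E$ from stripes by
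\[
\delta(E):=\int_1^2\LL_E(\widehat G_\lambda)\,d\lambda\ge0.
\]
For a function $\kappa$ on $[0,1]$, let $\kappa^\sharp(k):=\int_0^1\kappa(1-t)\cos(kt)\,dt$.

\begin{lemma}\label{walk}
If $\kappa\in C^d([0,1])$, $\kappa^{(j)}(0)=0$ for $0\le j<d$, and $\kappa^{(d)}\ge0$, then $\LL_E(\kappa^\sharp)\ge0$.
\end{lemma}

\begin{proof}
Let $N:=\lfloor d/2\rfloor$. Replacing $E$ by $E\times\R$ changes neither $P(E)$ nor $\mu_E$, so we may assume that $E\subset\R^{2N+1}$. Define a radial function on $\R^{2N+1}$ by
\[
R(r):=\Big(-\frac1{2\pi r}\frac d{dr}\Big)^N\kappa\big((1-r)_+\big).
\]
It vanishes for $r\ge1$. For $r<1$ it is, by induction, a combination with non-negative coefficients of the functions $r^{j-2N}\kappa^{(j)}(1-r)$, $1\le j\le N$. Thus $R$ is non-negative and integrable. Integrating a radial function $R$ over two variables gives $2\pi\int_r^\infty R(r')r'\,dr'$, which undoes one application of $-\frac1{2\pi r}\frac d{dr}$. The marginal of $R$ on a line is therefore $\kappa((1-|t|)_+)$, and so $\widehat R=2\kappa^\sharp$. By \eqref{fourierside} and \eqref{realside}, $\LL_E(\kappa^\sharp)=\int R\,\phi_E\ge0$.
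\end{proof}

We can now prove the main estimate.

\begin{proposition}\label{stability}
For every $\varphi$ with $\|\varphi\|_*<\infty$,
\[
|\LL_E(\varphi)|\les\|\varphi\|_*\,\delta(E).
\]
\end{proposition}

\begin{proof}
Write $\delta:=\delta(E)$ and let $n\in\{d,d+1\}$ be odd. Fix $n$ disjoint non-degenerate closed subintervals of $[1,2]$. In the $i$-th one, choose $\lambda_i$ with $0\le\LL_E(\widehat G_{\lambda_i})\les\delta$. For $j\ge1$ and $l\in\{0,1,2\}$, let
\[
\Pi(k):=\prod_{i=1}^n(k^2+\lambda_i),\qquad \psi_{j,l}(k):=\frac{1+\cos k}{\Pi(k)\,(k^2-k_j^2)^l}.
\]
These functions are smooth, since $1+\cos k$ has a double zero at each $k_j$. The function $\psi_0:=\psi_{j,0}$ does not depend on $j$.

\emph{Step 1.} We show that, uniformly in $j$ and $l$,
\begin{equation}\label{basis}
|\LL_E(\psi_{j,l})|\les\delta.
\end{equation}
The function $y_\lambda(t):=\sinh(\sqrt\lambda t)/\sqrt\lambda$ is entire in $\lambda$, and a direct integration gives
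\begin{equation}\label{certificate}
\frac{1+\cosh\sqrt\lambda}{k^2+\lambda}=\frac{1+\cos k}{k^2+\lambda}+y_\lambda^\sharp(k).
\end{equation}
For $k\ge0$, $k\ne k_j$, take the divided difference of \eqref{certificate} in $\lambda$ at the nodes $\lambda_1,\dots,\lambda_n$ and $-k_j^2$, the last one with multiplicity $l$. We compute the three terms.

On the left, the node $-k_j^2$ does not contribute, because $1+\cosh\sqrt\lambda$ has a double zero there. Since $n$ is odd, the first term on the right gives $(-1)^l\psi_{j,l}$. Finally, the Laplace transform of $y_\lambda$ is $(z^2-\lambda)^{-1}$, whose divided difference is the product of its values at the nodes. The divided difference of $y_\lambda$ is therefore $\kappa_{j,l}$, where
\[
\kappa_{j,0}=\kappa_0:=y_{\lambda_1}*\dots*y_{\lambda_n},\qquad \kappa_{j,l+1}:=\kappa_{j,l}*y_{-k_j^2},
\]
and $*$ is convolution on $[0,\infty)$. We obtain, by continuity also at $k=k_j$,
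\[
(-1)^l\psi_{j,l}+\kappa_{j,l}^\sharp=\sum_{i=1}^n\frac{1+\cosh\sqrt{\lambda_i}}{(\lambda_i+k_j^2)^l\prod_{i'\ne i}(\lambda_i-\lambda_{i'})}\,\widehat G_{\lambda_i}.
\]
The coefficients are bounded, so
\begin{equation}\label{sumbound}
\big|(-1)^l\LL_E(\psi_{j,l})+\LL_E(\kappa_{j,l}^\sharp)\big|\les\delta.
\end{equation}

Consider first $l=0$. The function $\psi_0\ge0$ vanishes on the support of $\mu_{E_1}$, so $\LL_E(\psi_0)=\int\psi_0\,d\mu_E\ge0$. The function $\kappa_0$ is a power series with non-negative coefficients starting at $t^{2n-1}$, so $\LL_E(\kappa_0^\sharp)\ge0$ by Lemma \ref{walk}. By \eqref{sumbound}, both quantities are $\les\delta$.

Now let $l\in\{1,2\}$. On $[0,1]$ we have $|y_{-k_j^2}|\le1$, and $\kappa_0^{(d)}$ is non-negative and non-decreasing. Putting the derivatives on the factor $\kappa_0$ of the convolution gives $|\kappa_{j,l}^{(d)}|\le\kappa_0^{(d)}$ on $[0,1]$. Lemma \ref{walk} thus applies to $\kappa_0\pm\kappa_{j,l}$, and $|\LL_E(\kappa_{j,l}^\sharp)|\le\LL_E(\kappa_0^\sharp)\les\delta$. Together with \eqref{sumbound}, this proves \eqref{basis}.

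\emph{Step 2.} Let $\|\varphi\|_*\le1$ and $\Phi:=\Pi\varphi$. Since $M\ge2n+4$, the function $\Phi$ is bounded and $|\Phi|+|\Phi'|+|\Phi''|\les k^{-4}$ for $k\ge1$. The functions $\Pi\psi_{j,l}$ are bounded in $C^2([0,\infty))$ uniformly in $j$, and have a double zero at every $k_i$ with $i\ne j$. At $k=k_j+\epsilon$,
\[
\Pi\psi_{j,1}=\frac\epsilon{4k_j}+O(\epsilon^2),\qquad \Pi\psi_{j,2}=\frac1{8k_j^2}-\frac\epsilon{8k_j^3}+O(\epsilon^2).
\]
Set $b_{j,1}:=4k_j\Phi'(k_j)+4\Phi(k_j)$ and $b_{j,2}:=8k_j^2\Phi(k_j)$, so that $|b_{j,l}|\les j^{-2}$, and let
\[
\widetilde\varphi:=\varphi-\sum_{j\ge1}(b_{j,1}\psi_{j,1}+b_{j,2}\psi_{j,2}).
\]
Then $|\Pi\widetilde\varphi|\les1$ on $[0,\infty)$, $|(\Pi\widetilde\varphi)''|\les1$ on $[1,\infty)$, and $\Pi\widetilde\varphi$ vanishes together with its derivative at every $k_j$. By Taylor's formula, $|\Pi\widetilde\varphi|\les1+\cos k$, that is, $|\widetilde\varphi|\les\psi_0$. Hence $|\LL_E(\widetilde\varphi)|\les\int\psi_0\,d\mu_E\les\delta$. The series converges uniformly, and by \eqref{basis} its contribution to $\LL_E(\varphi)$ is also $\les\delta$.
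\end{proof}

The second part of the next lemma rests on the rigidity of the translation inequality \eqref{translation}, which is also proved in \cite{Reg}. We include an argument.

\begin{lemma}\label{equality}
We have $\phi_E(1/2)\les\delta(E)$. If $\delta(E)=0$, then $E$ is the image of $E_1$ under a rigid motion.
\end{lemma}

\begin{proof}
For radial $R\in C_c^\infty(B_1)$, Proposition \ref{stability}, \eqref{fourierside} and \eqref{realside} give $|\int R\,\phi_E|\les\|\widehat R\|_*\delta(E)$. Choosing $R\ge0$ supported in $B_1\setminus B_{1/2}$ and using the monotonicity of $\phi_E$, we get the first claim.

If $\delta(E)=0$, then $\phi_E=0$ on $[0,1]$. By continuity, the first inequality in \eqref{translation} is an equality on $B_1$. Thus $\sigma_E(\zeta)=\sigma_E(t\zeta)+\sigma_E((1-t)\zeta)$ for $\zeta\in B_1$ and $t\in(0,1)$. For each such $t$ and almost every $(x,y)$ with $|x-y|<1$, this means that
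\[
u(x)=u(y)\quad\Longrightarrow\quad u((1-t)x+ty)=u(x).
\]
Let $x_0,y_0$ be points of density one of $E$ with $|x_0-y_0|<1$. Choose $x$ and $y$ independently and uniformly in $x_0+B_r$ and $y_0+B_r$. Then $(1-t)x+ty\in E$ with probability tending to one as $r\to0$. The law of this point has density at least $c(t)r^{-d}$ on $(1-t)x_0+ty_0+B_{r/2}$, so $E$ has density one at $(1-t)x_0+ty_0$. The same applies to the complement of $E$.

In every open ball of diameter one, both $E$ and its complement are therefore convex up to null sets. So in such a ball $E$ is trivial or coincides with a half-space. By connectedness, the support of $D\chi_E$ is a union of whole hyperplanes. They are at mutual distance at least one, hence parallel. Since $E$ is periodic and $P(E)=1$, all consecutive distances equal one.
\end{proof}

For one-dimensional sets depending on a coordinate, $P(E)$ lies in $\frac2L\Z$. The next result is a quantitative version of this fact. Its use in Section \ref{sec:min} relies on the exponent $1/2$ being smaller than $1$.

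\begin{proposition}\label{quantization}
Let $L\ge1$ and $\DD(E):=\delta(E)+P_1(E)-1$. Then
\[
\dist\big(1,\tfrac2L\Z\big)\les L^{1/2}\DD(E).
\]
\end{proposition}

\begin{proof}
Write $\DD:=\DD(E)$. The left-hand side is at most $1/L$, so we may assume that $L^{3/2}\DD$ is smaller than a constant of our choice.

\emph{Step 1.} We show that $E$ is almost one-dimensional. The mean of $\Theta_E$ on $\partial B_r$ is $a_dr(P_1(E)-1)+\phi_E(r)$. By \eqref{split} and Lemma \ref{equality}, $\int_{B_{1/2}}X_i\les\DD$ for every $i$. Let $l:=\lceil L\rceil$. If a frequency $\xi$ with $|\xi|\ge1$ lies on no coordinate axis, then $|\xi_i|\ge1/d$ and $l|\xi_i^\perp|\ge2\pi$ for some $i$. By \eqref{cube}, the sum of $|\hat u(\xi)|^2$ over these frequencies is $\les L\DD$. Proposition \ref{stability} with $\varphi=\chi_{[0,1)}$ gives $\mu_E([0,1))\les\DD$. Hence
\[
m^2+\sum_i\|r_i\|^2\les L\DD.
\]
By the first part of Lemma \ref{fkn}, we may relabel the axes so that $\|u_1\|\ges1$. The second part then yields
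\begin{equation}\label{almost1d}
\|u-\bar u_1\|^2\les L\DD.
\end{equation}

\emph{Step 2.} We study the local amplitude of the first harmonic of $\bar u_1$. Fix an even non-negative $w\in C_c^\infty(\R)$ with $\sum_{j\in\Z}w(\cdot+j)=1$. Then $\widehat w(0)=1$ and $\widehat w=0$ on $2\pi\Z\setminus\{0\}$. For $x\in\R$ let
\[
\Psi(x):=\frac\pi2\int_\R w(x-y)e^{-i\pi y}\bar u_1(y)\,dy=\frac\pi2\sum_{k\in\frac{2\pi}L\Z}\widehat w(k-\pi)\,\hat u(ke_1)\,e^{i(k-\pi)x}.
\]
We have $\Psi(x+L)=e^{-i\pi L}\Psi(x)$. Since $|\bar u_1|\le1$ and $y\mapsto|\cos(\pi y+c)|$ has period one,
\[
|\Psi(x)|\le\frac\pi2\sup_{c\in\R}\int_\R w(x-y)|\cos(\pi y+c)|\,dy=1.
\]
For $l=0,1,2$, let $\varphi_l$ be the even part of the Schwartz function $\frac{\pi^2}4(k-\pi)^l\,\widehat w(k-\pi)^2$. By Parseval's identity, the means over $[0,L]$ of $|\Psi|^2$, $\im(\overline\Psi\Psi')$ and $|\Psi'|^2$ equal $\sum_{\xi\in\R e_1}\varphi_l(|\xi|)|\hat u(\xi)|^2$ for $l=0$, $1$ and $2$ respectively.

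Now $\int\varphi_0\,d\mu_{E_1}=1$, while $\varphi_1$ and $\varphi_2$ vanish at every $k_j$, and $\varphi_2\ge0$. We apply Proposition \ref{stability} to $\varphi_0$, $\varphi_1$, $\varphi_1^2$ and $\varphi_2$, and remove the frequencies outside $\R e_1$ by \eqref{almost1d}. With $\omega:=1-|\Psi|^2\in[0,1]$, this gives
\begin{gather*}
\fint\omega\les L\DD,\qquad \fint|\Psi'|^2\les\DD,\\
\Big|\fint\im(\overline\Psi\Psi')\Big|\le\Big|\int\varphi_1\,d\mu_E\Big|+\Big(\int\varphi_1^2\,d\mu_E\Big)^{1/2}\|u-\bar u_1\|\les L^{1/2}\DD.
\end{gather*}
In particular, by the Cauchy--Schwarz inequality, $\fint\omega|\Psi'|\les L^{1/2}\DD$.

\emph{Step 3.} Since $|\omega'|\le2|\Psi'|$,
\[
\sup\omega^2\le\fint\omega^2+4L\fint\omega|\Psi'|\les L^{3/2}\DD.
\]
We may therefore assume that $|\Psi|\ge1/2$, and write $\Psi=|\Psi|e^{i\vartheta}$ with $\vartheta$ smooth. Then $|\vartheta'|\le2|\Psi'|$ and $\vartheta'=\im(\overline\Psi\Psi')+\omega\vartheta'$, so $|\fint\vartheta'|\les L^{1/2}\DD$. As $\fint\vartheta'\in-\pi+\frac{2\pi}L\Z$, the proposition follows.
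\end{proof}

\section{Minimizers of the functional}\label{sec:min}

We first transfer the Yukawa inequality to the kernel $K$.

\begin{proposition}\label{comparison}
There is $h_0>0$ such that, for every $h\ge h_0$ and every periodic set $E$ with $P(E)=1$,
\[
\NN_{K^h}(E_1)-\NN_{K^h}(E)\ge\frac{c_0}4\,\delta(E).
\]
\end{proposition}

\begin{proof}
Let $A\ge2$ and split $K^h=Y_A+\eta(K^h-Y_A)+(1-\eta)(K^h-Y_A)$. We estimate the contribution of each part to the left-hand side. By Proposition \ref{yukawa}, the first contributes
\[
\frac{c_0}2\int_0^A\LL_E(\widehat G_\lambda)\lambda^{(p-d)/2}\,d\lambda\ge\frac{c_0}2\,\delta(E).
\]
By \eqref{fourierside}, Proposition \ref{stability} and Lemma \ref{approx}, the second contributes at least $-C[\eta(K^h-Y_A)]\,\delta(E)$. The third vanishes outside $B_{1/2}$. By \eqref{realside} and Lemma \ref{equality}, it contributes at least
\[
-\phi_E(1/2)\int(Y_A-K^h)_+\ge-C\,\delta(E)\int(Y_A-K^h)_+.
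\]
The constants do not depend on $A$ or $h$. We conclude by Lemma \ref{approx}, choosing first $A$ and then $h_0$ large.
\end{proof}

By Lemma \ref{stripes}, we can fix $t_0\in(0,1/h_0]$ such that $-S''(t)\sim t^{p-d-2}$ on $(0,t_0]$. If $P(E)\ge t_0$, then $\phi_E\ge0$ and $\sigma_E\le1$ imply
\[
\NN_K(E)\le J_1P(E),\qquad J_1:=\int K(\zeta)\min(a_d|\zeta|,1/t_0)\,d\zeta<J_c.
\]
We take $J_0\ge J_1$, and will increase it finitely many times. For $J\in(J_0,J_c)$,
\begin{equation}\label{largeper}
P(E)\ge t_0\quad\Longrightarrow\quad\Fj(E)\ge\Fj^{\rm iso}(E)>0.
\end{equation}

The energy of $E_{1/t}$ is $e(t):=Jt-S(t)$. It is strictly convex on $[0,t_0]$ and positive on $[t_0,\infty)$, with $e(0)=0$ and $e'(0^+)=J-J_c<0$. Hence it has a unique minimum point $t_J=:1/h_J$, and $e_J=e(t_J)<0$. Since $S'(t_J)=J$, we have $t_J\to0$ as $J\uparrow J_c$. Integrating the expansion of $S''$ gives
\begin{equation}\label{width}
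c_1+o(1)=\begin{cases}\beta\,(J_c-J)\,h_J^\beta&\text{if }p>d+1,\\ J/\log h_J&\text{if }p=d+1,\\ |\beta|\,J\,h_J^\beta&\text{if }d<p<d+1.\end{cases}
\end{equation}
In all cases we may assume that $2t_J\le t_0$ and $J\ges t_J^\beta$.

\begin{proof}[Proof of Theorem \ref{iso} and of Theorem \ref{main} i)]
Let $t:=P(E)$. If $t=0$ or $t\ge t_0$, then $\Fj^{\rm iso}(E)\ge0>e_J$. Otherwise $P(tE)=1$, and Proposition \ref{comparison} with $h=1/t$ gives, by \eqref{scaling},
\begin{equation}\label{lower}
\Fj^{\rm iso}(E)\ge e(t)+\frac{c_0}4\,t^{p-d}\delta(tE)\ge e_J.
\end{equation}
Equality forces $t=t_J$ and $\delta(tE)=0$. By Lemma \ref{equality}, $E$ is then the image of $E_{h_J}$ under a rigid motion. The converse is clear. If $L=2h_J|z|$, the rotated copy of $E_{h_J}$ with normal $z/|z|$ is $Q_L$-periodic, so the bound is attained.

Finally, $\Fj\ge\Fj^{\rm iso}$, and for a rotated copy of $E_{h_J}$ equality holds exactly when its normal is parallel to a coordinate axis. This gives Theorem \ref{main} i).
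\end{proof}

\begin{proof}[Proof of Theorem \ref{main} ii)]
Let $Lt_J\ge\Lambda$, let $E$ be a minimizer and let $t:=P(E)$. Comparing with stripes and with the empty set, we have
\begin{equation}\label{competitor}
\Fj(E)\le e(t')\qquad\text{for every non-negative }t'\in\tfrac2L\Z.
\end{equation}
By \eqref{largeper}, $t<t_0$, and thus $e(t)\le\Fj(E)$ by \eqref{lower} (trivially so if $t=0$). On $[t_J/2,2t_J]$ we have $e''\sim t_J^{p-d-2}$. Choosing $t'$ in \eqref{competitor} with $|t'-t_J|\le1/L$ and using the convexity of $e$, we obtain
\[
t_J^{p-d-2}\min\big(|t-t_J|,t_J/2\big)^2\les e(t)-e_J\les t_J^{p-d-2}L^{-2}.
\]
For $\Lambda$ large, it follows that $|t-t_J|\les1/L$, that $t\sim t_J$, and that $Lt\ge1$.

The set $tE$ has period $Lt$. Let $\DD:=\DD(tE)$. Since $\Fj(E)-\Fj^{\rm iso}(E)=Jt\,(P_1(tE)-1)$ and $Jt\ges t^{p-d}$, estimate \eqref{lower} gives
\[
\Fj(E)\ge e(t)+c\,t^{p-d}\DD
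\]
with $c\ges1$. Now let $t'$ be a point of $\frac2L\Z$ closest to $t$. Then $|t'-t|\le1/L$, and Proposition \ref{quantization} gives $|t'-t|\les t(Lt)^{1/2}\DD$. Between $t$ and $t'$ we have $|e'|\les t^{p-d-2}/L$. Therefore
\[
\Fj(E)\ge e(t')+\big(c-C(Lt)^{-1/2}\big)\,t^{p-d}\DD.
\]
If $\Lambda$ is large, \eqref{competitor} forces $\DD=0$. By Lemma \ref{equality} and $P_1(E)=P(E)$, the set $E$ consists of stripes of width $1/t$. Thus $t$ minimizes $e$ on $\frac2L\Z\cap[0,t_0]$. By strict convexity, $Lt/2$ is $\lfloor Lt_J/2\rfloor$ or $\lceil Lt_J/2\rceil$.
\end{proof}

From now on $\Lambda$ is fixed. For the remaining boxes we use the divergence of the cost of corners when $p\ge d+2$, which is the mechanism behind \cite{GR,DR1}.

\begin{lemma}\label{corner}
Let $p\ge d+2$ and $\rho,\bar L>0$. There is $c>0$ such that, for all sufficiently large $h$, all $L\le\bar L$, every $Q_L$-periodic set and every $i$,
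\[
\int_{B_\rho}K^hX_i\ge c\,(\log h)\,\|r_i\|^2.
\]
\end{lemma}

\begin{proof}
Fix a cube $Q\subset B_\rho\setminus B_{\rho/2}$ with sides parallel to the axes. Non-zero components of frequencies are at least $2\pi/\bar L$ in modulus, so \eqref{cube} with $l=1$ gives $\|r_i\|^2\le C\int_QX_i$. The cubes $2^{-j}Q$ are disjoint. For large $h$ and $0\le j\le\frac12\log_2h$, we have $K^h\ge\frac12|\zeta|^{-p}$ on $2^{-j}Q$. By \eqref{dilate},
\[
\int_{2^{-j}Q}K^hX_i\ge\frac14\,\rho^{-p}\,2^{j(p-d-2)}\int_QX_i.
\]
Summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iii)]
By part ii), we may assume that $L\le\Lambda h_J$. Rescale lengths by $h:=h_J$. The period, still called $L$, is now at most $\Lambda$, and the functional is a positive multiple of
\[
\F':=J'P_1-\NN_{K^h},\qquad J':=Jh^\beta=\int K^h|\zeta_1|\,d\zeta-(J_c-J)h^\beta.
\]
The last term is bounded by \eqref{width}. Since $|\zeta|^{-p}|\zeta_1|$ is not integrable at the origin, we can fix $\rho>0$ such that, for $J$ close to $J_c$,
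\begin{equation}\label{rho}
J'\ge1+\int_{B_\rho}K^h|\zeta_1|\,d\zeta\qquad\text{and}\qquad\int_{\R^d\setminus B_\rho}K^h\les1.
\end{equation}
Let $E$ be a non-trivial minimizer. By \eqref{parseval}, $\sigma_E\le1-m^2$, so
\[
0\ge\F'(E)\ge P_1(E)+\int_{B_\rho}K^h\Theta_E-C(1-m^2).
\]
The relative isoperimetric inequality in $Q_L$ gives $P_1(E)\ges L^{-1}(1-m^2)^{(d-1)/d}$, and hence $1-m^2\ges1$. By \eqref{split} and Lemma \ref{corner}, we also get $\|r_i\|^2\les1/\log h$ for every $i$. If $h$ is large, Lemma \ref{fkn} shows, after relabeling the axes, that $\|u_1\|\ges1$ and
\begin{equation}\label{transverse}
\sup_\zeta\sigma_E(\zeta_1^\perp)\le\|u-\bar u_1\|^2\les\|r_1\|^2.
\end{equation}

For $y\in[0,L)^{d-1}$, consider the competitor $E^y:=\{x:(x_1,y)\in E\}$. By slicing, the mean in $y$ of $P_1(E^y)$ is $P^1(E)$, and that of $\sigma_{E^y}(\zeta)$ is $\sigma_E(\zeta_1e_1)$. Using \eqref{split},
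\[
0\ge\F'(E)-\fint\F'(E^y)\,dy=J'\sum_{i\ge2}P^i(E)-\int K^h(\zeta)\sigma_E(\zeta_1^\perp)\,d\zeta+\frac12\int K^hX_1.
\]
We bound $\sigma_E(\zeta_1^\perp)$ by \eqref{translation} inside $B_\rho$ and by \eqref{transverse} outside. By \eqref{rho} and Lemma \ref{corner}, the right-hand side is at least $(c\log h-C)\|r_1\|^2$. For $J_0$ close enough to $J_c$, this forces $r_1=0$, and then $u=\bar u_1$ by \eqref{transverse}.

Returning to the original scale, $E$ depends only on $x_1$, so $t:=P(E)\in\frac2L\N$, and $t<t_0$ by \eqref{largeper}. Since $E_{1/t}$ is a competitor, \eqref{lower} gives $\delta(tE)=0$. Lemma \ref{equality} concludes the proof.
\end{proof}

\section{The Gamma-convergence result}\label{sec:gamma}

In this section $K=(1+|\zeta|^p)^{-1}$ and $p>d+1$. For $\tau\ge0$, let $K_\tau(\zeta):=(|\zeta|^p+\tau^{p/\beta})^{-1}$, so that $K_\tau=K^h$ with $h=\tau^{-1/\beta}$ when $\tau>0$. The rescaled functional of \cite{GR} is
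\begin{equation}\label{Ftau}
\F_{\tau,L}(E):=-P_1(E)+\int K_\tau\,\Theta_E,
\end{equation}
extended by $+\infty$ to sets of infinite perimeter. Indeed, for $J=J_c-\tau$, \eqref{scaling} gives $\widetilde\F_{J,hL}(hE)=h^{d-p}\F_{\tau,L}(E)$. On sets depending on one coordinate, $\F_{0,L}$ coincides with the limit functional of \cite{GR}.

\begin{proof}[Proof of Corollary \ref{gamma}]
Choose $\rho>0$ such that $\int_{\R^d\setminus B_\rho}K_\tau|\zeta_1|\ge2$ for all small $\tau$. Since $\Theta_E\ge0$, dropping the integral over $B_\rho$ gives $\F_{\tau,L}\ge P_1-C$. Equicoercivity follows from compactness in $BV$. For small $\tau>0$, the functional $\F_{\tau,L}$ is a positive multiple of $P_1$ minus a continuous functional, hence lower semicontinuous. As $\tau\downarrow0$, it increases to $\F_{0,L}$ by monotone convergence. An increasing family of lower semicontinuous functionals $\Gamma$-converges to its pointwise limit \cite{Br}, which proves the first claim.

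Let $p\ge d+2$ and $\F_{0,L}(E)<\infty$. By \eqref{split}, $\int_{B_1}K^hX_i$ stays bounded as $h\to\infty$. Lemma \ref{corner} gives $r_i=0$ for all $i$, and by Lemma \ref{fkn} the function $u$ depends on at most one coordinate. If instead $p<d+2$, let $E:=[0,L/2)^d+L\Z^d$. For $|\zeta|\le L/2$,
\[
\sigma_E(\zeta)=2\Big(2^{-d}-\prod_{i=1}^d\big(\tfrac12-|\zeta_i|/L\big)\Big).
\]
Hence $\Theta_E(\zeta)\le C(L)\min(|\zeta|^2,|\zeta|)$, and $\F_{0,L}(E)<\infty$.

The statement on minimizers is Theorem \ref{main} ii) in the rescaled variables, since $h_\tau^\star\to(c_1/\beta)^{1/\beta}$ by \eqref{width}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACO} G. Alberti, R. Choksi and F. Otto, Uniform energy distribution for an isoperimetric problem with long-range interactions, \emph{J. Amer. Math. Soc.} 22 (2009), 569--605.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

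\bibitem{Br} A. Braides, \emph{$\Gamma$-convergence for Beginners}, Oxford University Press, 2002.

\bibitem{DR1} S. Daneri and E. Runa, Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension, \emph{Arch. Ration. Mech. Anal.} 231 (2019), 519--589.

\bibitem{DR2} S. Daneri and E. Runa, Periodic striped configurations in the large volume limit, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 26 (2025), 885--918.

\bibitem{DR3} S. Daneri and E. Runa, A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions, arXiv:2406.13773.

\bibitem{FKN} E. Friedgut, G. Kalai and A. Naor, Boolean functions whose Fourier transform is concentrated on the first two levels, \emph{Adv. in Appl. Math.} 29 (2002), 427--437.

\bibitem{GD} T. Garel and S. Doniach, Phase transitions with spontaneous modulation: the dipolar Ising ferromagnet, \emph{Phys. Rev. B} 26 (1982), 325--329.

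\bibitem{GLL} A. Giuliani, J. L. Lebowitz and E. H. Lieb, Ising models with long-range antiferromagnetic and short-range ferromagnetic interactions, \emph{Phys. Rev. B} 74 (2006), 064420.

\bibitem{GLS} A. Giuliani, E. H. Lieb and R. Seiringer, Formation of stripes and slabs near the ferromagnetic transition, \emph{Comm. Math. Phys.} 331 (2014), 333--350.

\bibitem{GS} A. Giuliani and R. Seiringer, Periodic striped ground states in Ising models with competing interactions, \emph{Comm. Math. Phys.} 347 (2016), 983--1007.

\bibitem{GR} M. Goldman and E. Runa, On the optimality of stripes in a variational model with non-local interactions, \emph{Calc. Var. Partial Differential Equations} 58 (2019), 103; arXiv:1611.07228.

\bibitem{Ker} A. Kerschbaum, Striped patterns for generalized antiferromagnetic functionals with power law kernels of exponent smaller than $d+2$, arXiv:2101.02992.

\bibitem{Mu} S. M\"uller, Singular perturbations as a selection criterion for periodic minimizing sequences, \emph{Calc. Var. Partial Differential Equations} 1 (1993), 169--204.

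\bibitem{Reg} D. Reggiani, Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies, arXiv:2610.08485.

\bibitem{SZ} P. Sternberg and K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, \emph{Arch. Ration. Mech. Anal.} 141 (1998), 375--400.

\bibitem{Va} J. D. Vaaler, Some extremal functions in Fourier analysis, \emph{Bull. Amer. Math. Soc.} 12 (1985), 183--216.

\end{thebibliography}
\end{document}
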